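\documentclass[12pt]{amsart}

\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\ga}{\mathfrak a}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title[A short proof of quantum ergodicity in the Benjamini--Schramm limit]
{A short proof of quantum ergodicity in the Benjamini--Schramm limit
for locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Brumley, Marshall, Matz and Peterson established quantum ergodicity, in a fixed
spectral window, along uniformly discrete sequences of compact locally symmetric
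spaces with a uniform spectral gap that Benjamini--Schramm converge to their
universal cover. We give a short proof, based on one unfolding computation, the
spherical Plancherel theorem and the decay of matrix coefficients. It applies to
every root system, and the window need not avoid any hyperplanes.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\{\psi_j\}$ be an orthonormal basis of Laplace eigenfunctions on a closed
Riemannian manifold. If the geodesic flow is ergodic, then the measures
$|\psi_j|^2dx$ approach the uniform measure along a subsequence of density one.
This is the Quantum Ergodicity theorem \cite{Sni,Zel,CdV}, and it concerns large
eigenvalues on a fixed manifold.

One may instead keep the eigenvalues bounded and let the manifold grow. For
locally symmetric spaces of arbitrary rank, quantum ergodicity in this regime was
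recently obtained by Brumley--Marshall--Matz--Peterson
\cite[Theorem 1.1]{BMMP}. Our purpose is to give a short proof of their theorem.
The argument also removes two of its restrictions; the resulting statement is
Theorem \ref{thm:main} below.

\subsection{Review of literature}

The first result in the large volume regime is due to Anantharaman--Le Masson
\cite{AL}, for regular expander graphs with few short cycles.
Brooks--Le Masson--Lindenstrauss \cite{BLL} reproved it by wave propagation.
Their method was carried over to hyperbolic surfaces by Le Masson--Sahlsten
\cite{LS}, and to spaces of rank one by Abert--Bergeron--Le Masson \cite{ABL}.
Off-diagonal matrix elements on hyperbolic surfaces are treated in
\cite{Hip,HLMSU}.

In higher rank, Brumley--Matz \cite{BM} considered
$\mathrm{SL}_d(\mathbb R)$, and Peterson \cite{Pet} considered $\mathrm{PGL}_3$
over a non-archimedean local field. The paper \cite{BMMP} fills a gap in
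\cite{BM} and covers most semisimple real groups.

\subsection{The main result}\label{sec:main-result}

Throughout, $G$ is a product of non-compact connected simple real Lie groups
with trivial center, $K$ is a maximal compact subgroup, and $X=G/K$ carries the
metric defined by the Killing form. Let
$\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition,
$\ga\subset\mathfrak p$ a maximal abelian subspace, and $W$ the Weyl group.
A \emph{Maass form} on a compact quotient of $X$ is a joint eigenfunction of the
$G$-invariant differential operators. Its \emph{spectral parameter} is the
$\lambda\in\ga_\C^*/W$ for which the spherical function $\varphi_\lambda$ has
the same eigenvalues.

Let $\Gamma_n<G$ be torsion free cocompact lattices, and put
$Y_n=\Gamma_n\backslash X$ and $V_n=\vol(Y_n)$. Write $(Y_n)_{\le R}$ for the
set of points of injectivity radius at most $R$. We use the following terms in
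the same sense as \cite{BMMP}.
\begin{itemize}
\item The $Y_n$ \emph{Benjamini--Schramm converge} to $X$ if
$\vol((Y_n)_{\le R})/V_n\to0$ for each $R>0$.
\item The $\Gamma_n$ are \emph{uniformly discrete} if there is $r_0>0$ such that
$(Y_n)_{\le r_0}$ is empty for all $n$.
\item For a unitary representation $\pi$, let $q(\pi)$ be the infimum of those
$q\ge2$ for which the coefficients $\langle\pi(\cdot)v,w\rangle$ lie in $L^q$
for all $v,w$ in some dense subspace. A sequence $\pi_n$ has a \emph{uniform
spectral gap} if $\sup_nq(\pi_n)<\infty$.
\end{itemize}
We denote by $L^2_0(\Gamma_n\backslash G)$ the space of $L^2$-functions of mean
zero.

\begin{theorem}\label{thm:main}
Let $\Gamma_n<G$ be a uniformly discrete sequence of torsion free cocompact
lattices such that $Y_n$ Benjamini--Schramm converges to $X$. Assume that, for
some simple factor $G_1$ of $G$, the representations of $G_1$ on
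$L^2_0(\Gamma_n\backslash G)$ have a uniform spectral gap.

Choose any orthonormal basis $\{\psi_j^{(n)}\}$ of Maass forms for $L^2(Y_n)$,
with spectral parameters $\lambda_j^{(n)}$. Let $\Omega\subset\ga^*$ be compact
and $W$-invariant with non-empty interior, and let $N(\Omega,\Gamma_n)$ be the
number of $j$ with $\lambda_j^{(n)}\in\Omega$. If $a_n\in L^\infty(Y_n)$ and
$\sup_n\|a_n\|_\infty<\infty$, then
\[
\lim_{n\to\infty}\frac1{N(\Omega,\Gamma_n)}
\sum_{j:\,\lambda_j^{(n)}\in\Omega}
\Big|\int_{Y_n}a_n|\psi_j^{(n)}|^2\,dx-\frac1{V_n}\int_{Y_n}a_n\,dx\Big|^2=0.
\]
\end{theorem}

This contains \cite[Theorem 1.1]{BMMP}. There the reduced root system of $G_1$
must in addition be classical or of type $E_7$, and $\Omega$ must avoid finitely
many hyperplanes. Theorem \ref{thm:main} thus includes the types $E_6$, $E_8$,
$F_4$ and $G_2$, which are left open in \cite{BMMP}. Irreducibility of the
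lattices, also assumed there, is not needed as a separate hypothesis.

\subsection{Relation with preceding work}

The proof in \cite{BMMP}, which is the only earlier one we know of, propagates
the observable by averaging over expanding spherical shells. It then applies
Nevo's ergodic theorem \cite{Nev} to the intersections of translates of these
shells. The volumes of the intersections have to be bounded almost sharply. This
calls for new uniform estimates for spherical functions and a case-by-case study
of root systems, done by computer for $E_7$. A lower bound for the eigenvalues of
the propagator and a degenerate form of Brion's formula are needed as well.

None of these steps occurs here. We place the observable between two spectral
cutoffs and compute a trace. The observable then enters only through a matrix
coefficient, so that no intersections arise. The results we quote are textbook
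facts about the spherical transform and the bound of Cowling--Haagerup--Howe
\cite{CHH}; all are stated in Section \ref{sec:prelim}. We do not quote a limit
multiplicity theorem, as the lower bound for $N(\Omega,\Gamma_n)$ comes out of
the same computation. On the other hand, we do not recover the auxiliary
estimates of \cite{BMMP}, such as their Theorems 2.3, 2.4 and 5.1, and our
argument gives no rate of convergence.

The closest precedent for the method is the work of Bordenave--Letrouit--Sabri
\cite[Theorem 1.3]{BLS} on Schreier graphs. The plan of passing to narrow
spectral windows and estimating a trace through the correlations of the
observable is theirs, and they suggest adapting it to manifolds. We carry it out
with the spherical transform in place of their resolvent approximations. Decay
of correlations replaces Nevo's theorem also in \cite{HLMSU}, for hyperbolic
surfaces, and Qiu \cite[\S5]{Qiu} computes a similar trace from the squared
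modulus of the Bergman kernel. The thick-thin argument in Lemma
\ref{lem:unfold} follows \cite[Lemma 5.1]{LS}. Lemma \ref{lem:density} is an easy
spherical case of Sauvageot's density principle \cite{Sau}. That principle is
used for limit multiplicities in \cite{ABB}; for the use of the
Stone--Weierstrass theorem in the spherical case, see \cite[\S6]{Pet} and
\cite[\S3.8]{BMMP}.

\section{Sketch of proof and main technical theorems}\label{sec:sketch}

We state a limit formula and two consequences of it, and then deduce Theorem
\ref{thm:main}. The hypotheses of that theorem are in force from now on. We drop
the superscript from $\psi_j^{(n)}$ and $\lambda_j^{(n)}$, and regard functions
on $Y_n$ as right $K$-invariant functions on $\Gamma_n\backslash G$.

\subsection{The limit formula (Section \ref{sec:geometric})}

Let $\cC$ be the space of continuous, compactly supported, $W$-invariant
functions on $\ga_\C^*$, and let $\mu$ be the spherical Plancherel measure on
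$\ga^*$. The inverse spherical transform of $F\in\cC$ is
\begin{equation}\label{eq:kF}
k_F(g)=\int_{\ga^*}F(\lambda)\varphi_\lambda(g)\,d\mu(\lambda).
\end{equation}
To an observable $a_n\in L^\infty(Y_n)$ we attach its correlation function
\[
\omega_n(g)=\frac1{V_n}\int_{\Gamma_n\backslash G}
a_n(yg)\overline{a_n(y)}\,dy\qquad(g\in G).
\]

\begin{theorem}[Limit formula]\label{thm:limit}
Suppose that $\|a_n\|_\infty\le1$ for all $n$. For each fixed $F\in\cC$ we have,
as $n\to\infty$,
\begin{equation}\label{eq:limit}
\frac1{V_n}\sum_{j,l}F(\lambda_j)\overline{F(\lambda_l)}\,
|\langle a_n\psi_j,\psi_l\rangle|^2
=\int_G|k_F(g)|^2\,\omega_n(g)\,dg+o(1).
\end{equation}
\end{theorem}

The sum is finite, because the Laplace eigenvalue of $\psi_j$ is a polynomial in
$\lambda_j$ and $Y_n$ is compact. The spectral gap plays no part in this theorem.

\subsection{Spectral estimates (Section \ref{sec:spectral})}

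Taking $a_n=1$ in the limit formula controls the denominator in Theorem
\ref{thm:main}.

\begin{proposition}\label{prop:count}
We have $\liminf_{n\to\infty}N(\Omega,\Gamma_n)/V_n>0$.
\end{proposition}

Taking $a_n$ of mean zero controls the numerator, since the spectral gap then
forces $\omega_n$ to decay along $G_1$. Write $G=G_1\times G_2$, where $G_2$ is
the product of the other simple factors. A subscript $1$ or $2$ indicates the
object attached to $G_1$ or $G_2$.

\begin{theorem}[Window bound]\label{thm:window}
There is a constant $C$, depending only on $G_1$ and the spectral gap, with the
following property. Suppose that each $a_n$ has mean zero and
$\|a_n\|_\infty\le1$. For $i=1,2$, let $E_i\subset\ga_i^*$ be non-empty, compact
and $W_i$-invariant. Then
\[
\limsup_{n\to\infty}\frac1{V_n}
\sum_{j,l:\,\lambda_j,\lambda_l\in E_1\times E_2}
|\langle a_n\psi_j,\psi_l\rangle|^2\le C\,\mu_1(E_1)^2\,\mu_2(E_2).
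\]
\end{theorem}

The bound is quadratic in $\mu_1(E_1)$, so cutting a window into $L$ equal
pieces gains a factor of $L$ in the sum of the diagonal terms.

\subsection{Deduction of Theorem \ref{thm:main}}

After subtracting the mean from $a_n$ and dividing by a constant independent of
$n$, we may suppose that $a_n$ has mean zero and $\|a_n\|_\infty\le1$. Choose
closed balls $B_i\subset\ga_i^*$ about the origin with
$\Omega\subset B_1\times B_2$, and let $L$ be a positive integer.

Since $\mu_1$ has a locally bounded density, the $\mu_1$-measure of a ball about
the origin depends continuously on the radius and vanishes at radius zero. Hence
$B_1$ is the union of $L$ sets of the form
$E_1=\{\lambda\in\ga_1^*:r\le\|\lambda\|\le r'\}$, each of measure
$\mu_1(B_1)/L$. Apply Theorem \ref{thm:window} to each $E_1\times B_2$, keep
only the terms $j=l$, and add the results. This gives
\[
\limsup_{n\to\infty}\frac1{V_n}\sum_{j:\,\lambda_j\in\Omega}
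|\langle a_n\psi_j,\psi_j\rangle|^2
\le L\cdot C\Big(\frac{\mu_1(B_1)}{L}\Big)^2\mu_2(B_2).
\]
The left side does not depend on $L$, so it is zero. By Proposition
\ref{prop:count} we may replace $V_n$ with $N(\Omega,\Gamma_n)$, and Theorem
\ref{thm:main} follows. \qed

\section{Preliminaries}\label{sec:prelim}

This section fixes the normalizations, lists the results we quote, and proves
an approximation lemma.

\subsection{Basic notation}

We give $K$ its probability Haar measure, and normalize Haar measure on $G$ so
that the quotient measure on $X$ is the Riemannian volume. Then
$\vol(\Gamma_n\backslash G)=V_n$. Fix an Iwasawa decomposition
$G=N\exp(\ga)K$, and define $A(g)\in\ga$ by $g\in N\exp(A(g))K$. Let $\rho$ be
half the sum of the positive roots, counted with multiplicity. The Killing form
gives a $W$-invariant norm on $\ga^*$, which we extend to $\ga_\C^*$ by
$\|\lambda\|^2=\|\Re\lambda\|^2+\|\Im\lambda\|^2$.

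\subsection{Spherical functions and the spherical transform}

For $\lambda\in\ga_\C^*$ put
\[
\varphi_\lambda(g)=\int_Ke^{(i\lambda+\rho)(A(kg))}\,dk,
\qquad \Xi=\varphi_0 .
\]
The function $\varphi_\lambda(g)$ is continuous in $(\lambda,g)$,
bi-$K$-invariant in $g$, and equal to $1$ for $g\in K$. Taking absolute values
in the integral gives
\begin{equation}\label{eq:Xi}
|\varphi_\lambda|\le\Xi\qquad(\lambda\in\ga^*).
\end{equation}
Let $\cH$ be the convolution algebra of smooth, compactly supported,
bi-$K$-invariant functions on $G$. The spherical transform of $f\in\cH$ is
$\widehat f(\lambda)=\int_Gf(g)\varphi_\lambda(g^{-1})\,dg$.

We need six classical facts. The numbers in the first five refer to
\cite[Chapter IV]{Hel}.

\begin{enumerate}
\item[(S1)] (Theorem 4.3, Lemma 4.4.) We have $\varphi_\lambda=\varphi_\nu$
exactly when $\nu\in W\lambda$. Moreover
$\overline{\varphi_\lambda(g^{-1})}=\varphi_{\bar\lambda}(g)$.

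\item[(S2)] (Proposition 2.4.) A joint eigenfunction $\psi$ on $X$ with
parameter $\lambda$ satisfies
$\int_K\psi(xkg)\,dk=\psi(x)\varphi_\lambda(g)$ for all $x,g\in G$. The case
$\psi=\varphi_\lambda$ gives $\widehat{f*h}=\widehat f\,\widehat h$ for
$f,h\in\cH$.

\item[(S3)] (Theorem 8.1.) If $\varphi_\lambda$ is bounded, then
$\|\Im\lambda\|\le\|\rho\|$.

\item[(S4)] (Theorem 7.1.) For $f\in\cH$, the function $\widehat f$ is entire
and $W$-invariant, and it tends to $0$ as $\lambda\to\infty$ with $\Im\lambda$
bounded.

\item[(S5)] (Theorem 7.5, the Plancherel theorem.) The map $f\mapsto\widehat f$
extends to a unitary map from $L^2(K\backslash G/K)$ onto $L^2(\ga^*,\mu)^W$.
Here $d\mu$ is a positive multiple of $|c(\lambda)|^{-2}d\lambda$, where $c$ is
Harish-Chandra's function. Of this density we use only that it is locally
bounded and almost everywhere positive.

\item[(S6)] We have $\int_G\Xi(g)^{2+\varepsilon}\,dg<\infty$ for every
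$\varepsilon>0$. Indeed, on the positive Weyl chamber
$\Xi(e^H)\ll(1+\|H\|)^de^{-\rho(H)}$ for some $d$ \cite[Theorem 4.6.4]{GV},
while Haar measure has density $O(e^{2\rho(H)})$ in Cartan coordinates.
\end{enumerate}

For $F\in L^2(\ga^*,\mu)^W$ let $k_F$ be the preimage of $F$ under the map in
(S5). Thus $\|k_F\|_2=\|F\|_{L^2(\mu)}$, and $k_{\widehat f}=f$ for $f\in\cH$.
For $F\in\cC$ this agrees with \eqref{eq:kF}, as one sees by pairing with
$f\in\cH$ and applying Fubini's theorem.

All of the above applies to $G_1$ and $G_2$. We have $K=K_1\times K_2$,
$\ga^*=\ga_1^*\oplus\ga_2^*$, $W=W_1\times W_2$, and
\begin{equation}\label{eq:product}
\varphi_{(\nu_1,\nu_2)}(g_1,g_2)=\varphi_{\nu_1}(g_1)\varphi_{\nu_2}(g_2),
\qquad\mu=\mu_1\otimes\mu_2 .
\end{equation}
If $G$ is simple, then $G_2$ and $\ga_2^*$ are single points of mass one.

\subsection{Spectral gap}

The spectral gap is used only through the following bound.

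\begin{proposition}[Cowling--Haagerup--Howe \cite{CHH}]\label{prop:CHH}
Let $\pi$ be a unitary representation of $G_1$, and let $m$ be an integer with
$q(\pi)<2m$. If $v$ and $w$ are $K_1$-fixed vectors, then
\[
|\langle\pi(g)v,w\rangle|\le\|v\|\,\|w\|\,\Xi_1(g)^{1/m}\qquad(g\in G_1).
\]
\end{proposition}

We recall how this form is obtained. Matrix coefficients are bounded, so those
of a dense subspace of $\pi$ lie in $L^{2m}$. By H\"older's inequality, those of
a dense subspace of $\pi^{\otimes m}$ lie in $L^2$. Hence $\pi^{\otimes m}$ is
weakly contained in the regular representation \cite[Theorem 1]{CHH}. In such a
representation the coefficients of $K_1$-fixed unit vectors are bounded by
$\Xi_1$ \cite[Theorem 2]{CHH}, and one applies this to $v^{\otimes m}$ and
$w^{\otimes m}$.

\subsection{Approximation by spherical transforms}

Consider the closed $W$-invariant set
\[
\Sigma=\{\lambda\in\ga_\C^*:\ \|\Im\lambda\|\le\|\rho\|,\ \
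\bar\lambda\in W\lambda\}.
\]
It contains $\ga^*$, and it also contains every $\lambda_j$. To see the latter,
note that (S2) and the $K$-invariance of $\psi_j$ give
\[
\varphi_{\lambda_j}(g)=\int_{\Gamma_n\backslash G}
\psi_j(xg)\overline{\psi_j(x)}\,dx .
\]
Thus $|\varphi_{\lambda_j}|\le1$ and
$\varphi_{\lambda_j}(g)=\overline{\varphi_{\lambda_j}(g^{-1})}$, so that
$\lambda_j\in\Sigma$ by (S3) and (S1).

\begin{lemma}\label{lem:density}
For each $F\in\cC$ there is $h\in\cH$ such that $|F|\le|\widehat h|$ and the
following holds. For every $\eta>0$ there is $f\in\cH$ with
$|F-\widehat f|\le\eta|\widehat h|$ on $\Sigma$.
\end{lemma}

\begin{proof}
If $h\in\cH$ is non-negative, has integral one, and is supported close enough to
$K$, then $|\widehat h-1|<1/2$ on any prescribed compact subset of $\ga_\C^*$.
After multiplying by a constant, we obtain $h\in\cH$ with $|\widehat h|>|F|$ on
the support of $F$. Then $F=F'\widehat h$ for some $F'\in\cC$.

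By (S2) and (S4), the transforms $\widehat u$ with $u\in\cH$ form a subalgebra
of $C_0(\Sigma/W)$. They have no common zero, as we have just seen, and they
separate points by (S1). The subalgebra is closed under complex conjugation: by
(S1) and the definition of $\Sigma$, the transform of
$g\mapsto\overline{u(g^{-1})}$ agrees on $\Sigma$ with the conjugate of
$\widehat u$. The Stone--Weierstrass theorem therefore provides $u\in\cH$ with
$|F'-\widehat u|\le\eta$ on $\Sigma$. Take $f=u*h$.
\end{proof}

\section{Geometric estimate and the limit formula}\label{sec:geometric}

In this section we prove Theorem \ref{thm:limit}. We assume
$\|a_n\|_\infty\le1$, so that $|\omega_n|\le1$.

\subsection{Reduction to a kernel}

For a $W$-invariant function $F$ on $\Sigma$ with
$\sum_j|F(\lambda_j)|^2<\infty$, define $\cK_F\in L^2(Y_n\times Y_n)$ by
\begin{equation}\label{eq:kernel}
\cK_F(x,y)=\sum_jF(\lambda_j)\psi_j(x)\overline{\psi_j(y)},
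\qquad\text{so that}\quad\|\cK_F\|_2^2=\sum_j|F(\lambda_j)|^2 .
\end{equation}
If $F$ is also square-integrable for $\mu$, put
\[
S_n(F)=\frac1{V_n}\iint_{Y_n\times Y_n}
|\cK_F(x,y)|^2a_n(x)\overline{a_n(y)}\,dx\,dy,
\qquad
I_n(F)=\int_G|k_F|^2\,\omega_n\,dg .
\]
For $F\in\cC$ the sum defining $\cK_F$ is finite. When we expand the square, the
term indexed by $(j,l)$ contributes
\[
\frac1{V_n}F(\lambda_j)\overline{F(\lambda_l)}
\int_{Y_n}a_n\psi_j\overline{\psi_l}\,dx
\int_{Y_n}\overline{a_n}\,\overline{\psi_j}\,\psi_l\,dy
\]
to $S_n(F)$. Thus $S_n(F)$ is the left side of \eqref{eq:limit}, and we must
show that $S_n(F)-I_n(F)\to0$.

\subsection{Compactly supported kernels}

We first prove this with a spherical transform in place of $F$.

\begin{lemma}\label{lem:unfold}
For each $f\in\cH$ there are constants $R$ and $M=M_f$, independent of $n$, such
that
\[
\frac1{V_n}\|\cK_{\widehat f}\|_2^2\le M\|f\|_2^2
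\qquad\text{and}\qquad
|S_n(\widehat f)-I_n(\widehat f)|
\le M\|f\|_2^2\,\frac{\vol((Y_n)_{\le R})}{V_n}.
\]
\end{lemma}

\begin{proof}
Put $P_f(x,y)=\sum_{\gamma\in\Gamma_n}f(y^{-1}\gamma x)$. The sum is locally
finite and defines a continuous function on $Y_n\times Y_n$. We unfold in $y$,
and then use the $K$-invariance of $f$ and (S2), to get
\[
\int_{Y_n}P_f(x,y)\psi_j(y)\,dy
=\int_Gf(g)\psi_j(xg^{-1})\,dg
=\widehat f(\lambda_j)\psi_j(x).
\]
Hence $\sum_j|\widehat f(\lambda_j)|^2<\infty$ and $\cK_{\widehat f}=P_f$.

We shall compare $|P_f|^2$ with $P_{|f|^2}$. Unfolding the latter in $x$ and
substituting $x=yg$ gives
\begin{gather}
\int_{Y_n}P_{|f|^2}(x,y)\,dx=\|f\|_2^2\qquad(y\in Y_n),\label{eq:unfold1}\\
\frac1{V_n}\iint_{Y_n\times Y_n}P_{|f|^2}(x,y)a_n(x)\overline{a_n(y)}\,dx\,dy
=\int_G|f(g)|^2\omega_n(g)\,dg=I_n(\widehat f).\label{eq:unfold2}
\end{gather}

Choose $R$ so that $f(y^{-1}x)=0$ whenever $xK$ and $yK$ are at distance at
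least $R$. Being discrete and torsion free, $\Gamma_n$ acts freely on $X$. The
non-zero terms of $P_f(x,y)$ therefore correspond to distinct points of the
orbit $\Gamma_nxK$ in the ball of radius $R$ about $yK$. If
$y\notin(Y_n)_{\le R}$, there is at most one such point. For arbitrary $y$,
uniform discreteness shows that the balls of radius $r_0/2$ about these points
are disjoint. Their number is thus at most $M=v(R+r_0/2)/v(r_0/2)\ge1$, where
$v(r)$ is the volume of a ball of radius $r$ in $X$. By the Cauchy--Schwarz
inequality,
\begin{equation}\label{eq:compare}
|P_f|^2\le MP_{|f|^2}\ \text{ everywhere},\qquad
|P_f|^2=P_{|f|^2}\ \text{ when }y\notin(Y_n)_{\le R}.
\end{equation}

The first assertion follows from \eqref{eq:compare} and \eqref{eq:unfold1}. For
the second, \eqref{eq:unfold2} and \eqref{eq:compare} give
\[
|S_n(\widehat f)-I_n(\widehat f)|
\le\frac1{V_n}\iint_{Y_n\times Y_n}\big||P_f|^2-P_{|f|^2}\big|\,dx\,dy
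\le\frac M{V_n}\int_{(Y_n)_{\le R}}\int_{Y_n}P_{|f|^2}\,dx\,dy,
\]
and we apply \eqref{eq:unfold1} once more.
\end{proof}

\subsection{Proof of Theorem \ref{thm:limit}}

Let $F\in\cC$ and $0<\eta\le1$. Take $h$ and $f$ from Lemma \ref{lem:density},
and note that $h$ does not depend on $\eta$. On $\Sigma$, and hence both on
$\ga^*$ and at every $\lambda_j$, we have
\[
|F-\widehat f|\le\eta|\widehat h|,\qquad|F|\le|\widehat h|,\qquad
|\widehat f|\le2|\widehat h| .
\]
On any measure space,
$\big\||\alpha|^2-|\beta|^2\big\|_1
\le\|\alpha-\beta\|_2(\|\alpha\|_2+\|\beta\|_2)$.
We apply this to $\cK_F$ and $\cK_{\widehat f}$, computing the norms by
\eqref{eq:kernel}. With the first bound of Lemma \ref{lem:unfold} for $h$, we
find
\[
|S_n(F)-S_n(\widehat f)|\le\frac{3\eta}{V_n}\|\cK_{\widehat h}\|_2^2
\le3\eta M_h\|h\|_2^2 .
\]
We apply it also to $k_F$ and $f$, computing the norms by (S5), and find
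\[
|I_n(F)-I_n(\widehat f)|\le3\eta\|h\|_2^2 .
\]
Finally, $S_n(\widehat f)-I_n(\widehat f)\to0$ by Lemma \ref{lem:unfold} and
Benjamini--Schramm convergence. Therefore
\[
\limsup_{n\to\infty}|S_n(F)-I_n(F)|\le3\eta(M_h+1)\|h\|_2^2 ,
\]
and we let $\eta\to0$. \qed

\section{Spectral estimates}\label{sec:spectral}

It remains to derive Proposition \ref{prop:count} and Theorem \ref{thm:window}
from the limit formula.

\subsection{Proof of Proposition \ref{prop:count}}

Take $a_n=1$. Then $\omega_n=1$ and
$\langle a_n\psi_j,\psi_l\rangle=\delta_{jl}$, so Theorem \ref{thm:limit} and
(S5) give
\begin{equation}\label{eq:multiplicity}
\lim_{n\to\infty}\frac1{V_n}\sum_j|F(\lambda_j)|^2
=\int_{\ga^*}|F|^2\,d\mu\qquad(F\in\cC).
\end{equation}

We need an $F$ that vanishes at all non-real spectral parameters. Choose an
interior point $\nu$ of $\Omega$ with trivial stabilizer in $W$. Let
$U\subset\ga_\C^*$ be the open ball of radius $r$ about $\nu$, with $r$ so small
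that $U\cap\ga^*\subset\Omega$ and $U\cap wU=\emptyset$ for all $w\ne1$. The
ball $U$ is stable under conjugation. If $\lambda\in U\cap\Sigma$, then
$\bar\lambda=w\lambda$ for some $w\in W$, and this point lies in $U\cap wU$.
Hence $w=1$ and $\lambda$ is real. It follows that $WU\cap\Sigma\subset\Omega$.

The function $F(\lambda)=\max\{0,\,1-\dist(\lambda,W\nu)/r\}$ belongs to $\cC$,
is at most $1$, and vanishes outside $WU$. Thus
$N(\Omega,\Gamma_n)\ge\sum_jF(\lambda_j)^2$. The integral in
\eqref{eq:multiplicity} is positive, since the density of $\mu$ is positive
almost everywhere. \qed

\subsection{Proof of Theorem \ref{thm:window}}

Let $\pi_n$ be the representation of $G$ by right translation on
$L^2_0(\Gamma_n\backslash G)$. By the uniform spectral gap, there is an integer
$m$ with $q(\pi_n|_{G_1})<2m$ for all $n$. We put
\[
C=\int_{G_1}\Xi_1(g_1)^{2+1/m}\,dg_1,
\]
which is finite by (S6).

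As $a_n$ has mean zero, it lies in $L^2_0(\Gamma_n\backslash G)$. For
$g_2\in G_2$, both $a_n$ and $\pi_n(g_2)a_n$ are fixed by $K_1$, because $G_2$
commutes with $K_1$. Both have norm at most $V_n^{1/2}$. Proposition
\ref{prop:CHH} therefore gives
\begin{equation}\label{eq:decay}
|\omega_n(g_1,g_2)|=\frac1{V_n}|\langle\pi_n(g_1)\pi_n(g_2)a_n,a_n\rangle|
\le\Xi_1(g_1)^{1/m}.
\end{equation}

For $\delta>0$ and $i=1,2$, define
$F_i(\nu)=\max\{0,\,1-\dist(\nu,E_i)/\delta\}$ on $\ga_{i,\C}^*$, and let
$F(\nu_1,\nu_2)=F_1(\nu_1)F_2(\nu_2)$. Then $F\in\cC$, and
$k_F(g_1,g_2)=k_{F_1}(g_1)k_{F_2}(g_2)$ by \eqref{eq:product}. We bound the
first factor pointwise, using \eqref{eq:kF} and \eqref{eq:Xi}, and compute the
norm of the second by (S5):
\[
|k_{F_1}(g_1)|\le\|F_1\|_{L^1(\mu_1)}\,\Xi_1(g_1),\qquad
\|k_{F_2}\|_{L^2(G_2)}=\|F_2\|_{L^2(\mu_2)} .
\]
Together with \eqref{eq:decay}, this shows that for every $n$
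\[
\int_G|k_F|^2\,|\omega_n|\,dg
\le C\,\|F_1\|_{L^1(\mu_1)}^2\,\|F_2\|_{L^2(\mu_2)}^2 .
\]
Now $F\ge0$ everywhere, so every term on the left of \eqref{eq:limit} is
non-negative, and $F=1$ on $E_1\times E_2$. Hence Theorem \ref{thm:limit} yields
\[
\limsup_{n\to\infty}\frac1{V_n}
\sum_{j,l:\,\lambda_j,\lambda_l\in E_1\times E_2}
|\langle a_n\psi_j,\psi_l\rangle|^2
\le C\,\|F_1\|_{L^1(\mu_1)}^2\,\|F_2\|_{L^2(\mu_2)}^2 .
\]
As $\delta\to0$, the function $F_i$ decreases to the indicator function of
$E_i$. By dominated convergence the right side tends to
$C\mu_1(E_1)^2\mu_2(E_2)$. This proves Theorem \ref{thm:window}, and with it
Theorem \ref{thm:main}. \qed

\end{document}
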